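\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\Sm}{\widehat{\mathsf{S}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\Vs}{V^{\mathrm{self}}}
\newcommand{\Ve}{V^{\mathrm{ext}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\divop}{div}

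\title{Non-Uniqueness for the Unforced Two-Dimensional\\
Euler Equations up to the Threshold\\ of Yudovich's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yudovich proved uniqueness for the two-dimensional Euler equations when the
vorticity satisfies $\|\omega\|_{L^p}\le\Theta(p)$ for a nondecreasing function
with $\int^\infty\mathrm{d}p/(p\Theta(p))=\infty$. We prove that this condition
is sharp. Whenever the integral converges, there is a compactly supported datum
with $\|\omega_0\|_{L^p}\le\Theta(p)$ that has, without force and on every
interval $[0,T]$, a continuum of renormalized solutions. All of them conserve
the kinetic energy and the distribution of the vorticity. Thus uniqueness holds
for growth like $\log p$ and fails for growth like $(\log p)^{1+\varepsilon}$.
The earlier examples have norms growing faster than $p$. The result holds in the
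plane, on the torus and in the disk. The proof creates a logarithmically large
strain that changes sign at prescribed times, and uses it to pass a perturbation
along a chain of wave packets.
\end{abstract}

\section{Introduction}

The vorticity of a two-dimensional ideal fluid, in the absence of force, solves
\begin{equation}
\label{eq:euler}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad
v=\nabla^\perp\psi,\qquad \Delta\psi=\omega,\qquad \omega(0)=\omega_0,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. Yudovich proved uniqueness for
bounded vorticity in \cite{Y63}, and for a class of unbounded vorticities in
\cite{Y95}; see also \cite{CS}. To state the second result, let
$\Theta\colon[1,\infty)\to[1,\infty)$ be nondecreasing, and let $Y^\Theta$
consist of the $\omega$ with $\sup_{p}\|\omega\|_{L^p}/\Theta(p)<\infty$. For two
solutions of finite energy with vorticity in $L^\infty_tY^\Theta$, the squared
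$L^2$ distance $E$ of the velocities satisfies $E'\le Cp\Theta(p)E^{1-1/p}$ for
$p\ge2$. The choice $p=\log(1/E)$ gives uniqueness provided that
\begin{equation}
\label{eq:osgood}
\int_1^\infty\frac{\mathrm{d}p}{p\,\Theta(p)}=\infty .
\end{equation}

Non-uniqueness with vorticity in $L^\infty_tL^p_x$ was obtained with a force by
Vishik \cite{Vishik}, and without force, for some $p>1$, by Bru\`e, Colombo and
Kumar \cite{BCK}. Unforced examples for large $p$ are very recent. They are due
to Coiculescu \cite{Co1,Co2}, to Choi \cite{Choi}, and to Hou, Qin, Song and
Zhang \cite{HQSZ1,HQSZ2}; see also \cite{Hex}. The $L^p$ norms of the datum grow
exponentially in $p$ in \cite{Co1,Co2}, and like $p^{4+\varepsilon}$ in
\cite{Choi}. The best result known to us is that of \cite{HQSZ2}: uniqueness
fails in $Y^\Theta$ if $\int^\infty\mathrm{d}p/\Theta(p)<\infty$, for instance
for growth like $p(\log p)^{1+\varepsilon}$. That paper also shows that its
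condition is optimal among stationary arrays of radial vortices with zero
circulation. A full power of $p$ separates it from \eqref{eq:osgood}, whose
sharpness is left open there. We close this gap.

\begin{theorem}
\label{thm:main}
Let the domain be $\R^2$, $\mathbb T^2$ or the unit disk. Let
$\Theta\colon[1,\infty)\to[1,\infty)$ be nondecreasing, with
\[
\int_1^\infty\frac{\mathrm{d}p}{p\,\Theta(p)}<\infty .
\]
There is a compactly supported $\omega_0$, odd in each variable and smooth away
from the origin, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|\omega_0\|_{L^p}\le\Theta(p)$ for every $p\in[1,\infty)$.
\item For every $T>0$, Equation~\eqref{eq:euler} has a continuum of global
renormalized weak solutions with datum $\omega_0$ that are pairwise distinct on
$[0,T]$.
\item Each of these solutions lies in $C([0,\infty);L^p)$ for every $p<\infty$,
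is equimeasurable with $\omega_0$ at all times, and has finite and constant
kinetic energy.
\end{enumerate}
\end{theorem}

Together with Yudovich's theorem this gives a characterization.

\begin{corollary}
On each of these domains, weak solutions with vorticity in $L^\infty_tY^\Theta$
and velocity in $L^\infty_tL^2_x$ are determined by their data if and only if
\eqref{eq:osgood} holds.
\end{corollary}

For example, take $\Theta(p)$ comparable to $\log p\,(\log\log p)^2$. Then
$\exp\exp(|\omega|^\gamma)$ is locally integrable for every $\gamma<1$, and
uniqueness still fails. For the linear continuity equation, the sharpness of the
Osgood condition is the subject of \cite{CK}. Unlike the datum of \cite{Co1},
ours changes sign, and we do not obtain a stationary solution. We make no claim
about vanishing viscosity, or about domains without two axes of symmetry.

As in \cite{Co1,Choi,HQSZ1,HQSZ2}, a perturbation is placed at a very small
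scale and travels outward through all scales in bounded time, and non-uniqueness
follows by compactness. In those works it grows at a rate limited by the size
of the vorticity. At scale $e^{-m}$ this size can be about $\Theta(m)$, which
accounts for the time $\int\mathrm{d}m/\Theta(m)$. To reach \eqref{eq:osgood} we
need the rate $m\Theta(m)$. The example of Bahouri and Chemin \cite{BC} provides
a strain of this size: vorticity of size $A$, odd in each variable and spread
over $h$ logarithmic scales, induces the velocity $cAh(x_1,-x_2)$ near the
origin. The proof has two parts, which control this strain and turn it into
growth.

In the first part we build \emph{drivers}. A driver waits as a thin filament
near the $x_2$-axis, where it has almost no effect. A weak strain, produced by
bounded vortices that we call \emph{timers}, brings it to the diagonal at a
prescribed time. During a time $1/A$ it stretches everything inside it by a
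factor $e^{Ch}$ and then undoes most of the stretching. Finally it leaves along
the $x_1$-axis. We describe this motion by a model that keeps only the leading
term of the Biot-Savart law. That term was isolated by Kiselev and \v Sver\'ak
\cite{KS} and Zlato\v s \cite{Z}, and related models appear in \cite{EJ}.

In the second part we place a chain of weak wave \emph{packets} in this strain.
Suppose that the crests of a packet are slightly bent. When the strain stretches
its wavelength to the size of its width, the packet interacts with itself and
creates a non-oscillating vorticity proportional to the bending. When the strain
has been reversed, this vorticity bends the crests of the next packet, and by a
larger amount. The transient growth of a wave goes back to Orr \cite{Orr}, its
repeated use resembles the echo chains of \cite{DM}, and a transfer from high to
low frequency by self-interaction drives the non-uniqueness in \cite{CP}. The
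initial perturbation is selected by nested intervals, as is the trigger in
\cite{HQSZ1}. No unstable eigenvalue and no machine computation is used.

Section~\ref{sec:prelim} collects kernel estimates and Section~\ref{sec:datum}
defines the datum. Sections~\ref{sec:background} and~\ref{sec:packets} carry out
the two parts just described, and Section~\ref{sec:proof} proves
Theorem~\ref{thm:main}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions}

A weak solution is \emph{renormalized} if $\Upsilon(\omega)$ solves the transport
equation with velocity $v$ and datum $\Upsilon(\omega_0)$ for every
$\Upsilon\in C^1(\R)$ with bounded derivative and $\Upsilon(0)=0$.

We work on $\R^2$ until the end of Section~\ref{sec:proof}. Every vorticity is
odd in $x_1$ and in $x_2$, and is identified with its restriction to
$Q=(0,\infty)^2$. On $Q$ we put
\[
y_i=\log\frac1{x_i},\qquad \rho=\min\{y_1,y_2\},\qquad
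\mu=\frac{y_1+y_2}2,\qquad d=y_2-y_1=\log\frac{x_1}{x_2}.
\]
We call $\rho=\mu-|d|/2$ the \textbf{depth} and $\{d=0\}$ the \textbf{diagonal}.
Lipschitz constants and distances between particles refer to the variable $y$,
unless another variable is named. A particle moves according to
\[
\dot y_1=-S_1,\qquad \dot y_2=S_2,\qquad\text{where}\quad
S_1=v_1/x_1,\quad S_2=-v_2/x_2 .
\]
We call $S_1$ and $S_2$ the \textbf{rates}. The \textbf{strain} of $\omega$ at
depth $\rho_0$ is
\[
\St[\omega](\rho_0)=\frac4\pi\int_{\{\rho<\rho_0\}}\frac{z_1z_2}{|z|^4}\,\omega(z)\dd z
=\frac1\pi\int_{\{\rho<\rho_0\}}\omega\sech^2d\,\dd y .
\]

\subsection{The Biot-Savart Law}

In complex notation the Green function of $Q$ is
$G(x,z)=\frac1{2\pi}\log(|x^2-z^2|/|x^2-\bar z^2|)$. Expanding the logarithms
gives
\begin{equation}
\label{eq:multipole}
G(x,z)=\frac1\pi\sum_{l\ge1}\frac1l\,\Im z^{2l}\,\Im x^{-2l}\qquad(|z|<|x|).
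\end{equation}
Moreover $S_1(x)=\int_Q\mathsf k(x,z)\omega(z)\dd z$ with
\begin{equation}
\label{eq:kernel}
\mathsf k(x,z)=\frac{2z_1}\pi\Big[\frac{z_2-x_2}{|x-z|^2|x+\bar z|^2}
+\frac{z_2+x_2}{|x-\bar z|^2|x+z|^2}\Big].
\end{equation}
The first term is the kernel of the half-plane $\{x_1>0\}$. The formula for $S_2$
is obtained by exchanging the indices. The first lemma is a variant of the key
lemma of \cite{KS,Z}.

\begin{lemma}
\label{lem:KS}
Let $\omega$ have compact support, let $|\omega|\le A$, and let $x\in Q$.
\begin{enumerate}
\item If $x_i=\max\{x_1,x_2\}$, then $|S_i(x)-\St[\omega](\rho(x))|\le CA$.
\item If $x_1\le x_2$ and
$\mathcal R(x)=(0,\frac{x_2}2)\times(\frac{x_2}2,\frac{3x_2}2)$, then
\[
|S_1(x)-\St[\omega](\rho(x))|\le CA+C(1+|d(x)|)
\sup_{z\in\mathcal R(x)}|\omega(z)-\omega(z_1,2x_2-z_2)| .
\]
The same holds with the indices exchanged.
\item If $\rho\ge0$ at $x$ and on $\supp\omega$, then $|S_i(x)|\le CA(1+y_i)$.
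\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $S_1$. For $|z|\ge4|x|$ we have
$|\mathsf k(x,z)-\mathsf k(0,z)|\le C|x||z|^{-3}$, and $\mathsf k(0,z)$ is the
kernel of the strain. The region $\{|z|\le4|x|\}$ contributes $O(A)$ to
$\St[\omega](\rho(x))$. In this region the second term of \eqref{eq:kernel} is at
most $C/(|x||x-z|)$, which has integral $O(1)$. The first term is at most
$C/(|x-z||x+\bar z|)$. If $x_1\ge x_2$ or $z\notin\mathcal R(x)$, then
$|x+\bar z|\ge c|x|$, and the same bound applies. On $\mathcal R(x)$ the first
term is odd in $z_2-x_2$, and its modulus has integral at most $C(1+|d(x)|)$,
because $|x+\bar z|\ge\max\{x_1,|x-z|\}$. This proves (a) and (b). They imply
(c), since $|\St[\omega](\rho)|\le CA\rho$.
\end{proof}

We will apply the lemma as follows. Let $\Omega$ be $L$-Lipschitz, let
$|\omega-\Omega|\le E$, and let both vanish outside a range of depths of length
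$Ch$. Then the supremum in (b) is at most $2E+CL$. Since $\int_\R\sech^2=2$, we
also have
\begin{equation}
\label{eq:diag}
\St[\omega](\rho_0)=\frac2\pi\int_{-\infty}^{\rho_0}\Omega|_{d=0}\dd\rho+O\big(h(E+L)\big).
\end{equation}

For distant sources we write
\[
\psi=-x_1x_2\Phi,\qquad \Phi(x)=\int\HH(x,z)\,\omega(z)\dd y(z),\qquad
\HH(x,z)=-\frac{z_1z_2}{x_1x_2}\,G(x,z),
\]
so that $S_1=\Phi+x_2\partial_2\Phi$ and $S_2=\Phi+x_1\partial_1\Phi$. We allow
$x$ to lie on the axes. Put $R=\max\{|x|,|z|\}$ and $\varpi=(z_1z_2)^2/R^4$, and
let $D$ stand for any product of at most five of the operators
$x_i\partial_{x_i}$, $z_i\partial_{z_i}$. We say that $z$ is
\textbf{$\ell$-separated} from $x$ if $|\rho(z)-\rho(x)|\ge\ell$, or if
$d(z)\ge\ell$ and $d(x)\le0$.

\begin{lemma}
\label{lem:sep}
\begin{enumerate}
\item If $z$ is $1$-separated from $x$, then
\[
|D\HH|\le C\varpi,\qquad |x_i\partial_{x_i}D\HH|\le C\varpi\,x_i^2/R^2 .
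\]
\item Let $\ell\ge1$ and $\rho(x)\ge1$. Suppose that every $z\in\supp\omega$ is
$\ell$-separated from $x$ and satisfies $|\omega(z)|\le C\rho(z)$. Then
$\Phi(x)-\St[\omega](\rho(x))$ and $x_i\partial_{x_i}D\Phi(x)$ are
$O(\rho(x)e^{-\ell})$, and $\int\varpi|\omega|\dd y\le C\rho(x)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Separation implies $|x-z|\ge cR$. There $G$ is smooth up to the axes, homogeneous
of degree $0$, and odd in each of its four variables. So $\HH/(z_1z_2)^2$ is
smooth, homogeneous of degree $-4$, and even in each variable. This gives (a).
Next, $\HH(0,z)=\frac1\pi\sech^2d(z)$ and
$\varpi\le Ce^{-2|d(z)|-4(\rho(z)-\rho(x))_+}$. By (a), the kernels of the first
two quantities in (b) are therefore at most
$Ce^{-2|d(z)|-2|\rho(z)-\rho(x)|}$. Integration gives (b).
\end{proof}

\begin{lemma}
\label{lem:small}
\begin{enumerate}
\item Let $\omega=\divop_xF$, where $F$ is supported in a Euclidean disk of
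radius $r_0$. Then, for $0<r\le r_0$,
$\|v\|_\infty\le Cr\|\omega\|_\infty+C\log(2r_0/r)\|F\|_\infty$.
\item Let $\omega$ be $L$-Lipschitz, with compact support in $\{d\le-\ell\}$,
$\ell\ge0$, and in a range of depths of length $h\ge1$. Then
$|S_1|+|S_2|\le ChLe^{-\ell/2}$ on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), cut off the Biot-Savart kernel smoothly at distance $r$ and integrate by
parts in the outer part. For (b), note that
$|S_i|\le\|\partial_1v_1\|_\infty=\|\partial_2v_2\|_\infty$. The part of the
support with $r\le z_2\le er$ has area at most $Ce^{-\ell}r^2$, and
$|\partial_2\omega|\le L/r$ on it. So it contributes at most $CLe^{-\ell/2}$ to
$\partial_2v_2$. There are $O(h)$ such parts.
\end{proof}

\section{The Datum}
\label{sec:datum}

\subsection{Scales and Stages}

The construction has two parameters. We first take $q>1$ close to $1$, and then
an integer $k_0$ large. Constants $C,c$ may depend on $q$, but not on $k_0$. The
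symbol $o(1)$ refers to $k_0\to\infty$. The letter $\eta$ denotes a quantity,
changing from line to line, that is as small as we wish when $q$ and $k_0$ are
chosen in this order. All these bounds are uniform in the remaining indices and
parameters.

Put $h_k=q^k$ for $k\in\mathbb Z$, and
\[
A_1=1,\qquad A_{k+1}=\min\{2A_k,\ \Theta(h_{k+1}),\ (k+1)^{3/2}\}.
\]
The sequence $A_k$ is nondecreasing. The hypothesis on $\Theta$ gives
$\sum1/\Theta(h_k)<\infty$. Since
$1/A_{k+1}\le1/(2A_k)+1/\Theta(h_{k+1})+(k+1)^{-3/2}$, the times
\[
t_k=\sum_{i\ge k}1/A_i
\]
are finite. This is the only use of that hypothesis. We have $t_{k_0}=o(1)$ and
\begin{equation}
\label{eq:Asmall}
e^{C\sqrt{A_k}}\le h_k^{o(1)}\qquad(k\ge k_0).
\end{equation}
For $k>k_0$, \textbf{stage} $k$ is the interval $[t_{k+1},t_k]$, with rescaled
time $\tau=A_k(t-t_{k+1})\in[0,1]$. The index decreases as time increases.

Fix $0<\tau_0<\tau_1<\tau_2<\tau_3<1$ and a smooth function $s(\tau)$ with
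$\supp s'\subset(0,1)$ that is monotone on each of $[0,\tau_1]$,
$[\tau_1,\tau_2]$ and $[\tau_2,1]$, and satisfies
\[
s(0)=0,\quad s(\tau_0)=10^4-5,\quad s(\tau_1)=10^4,\quad s(\tau_2)=40,\quad
s(\tau_3)=45,\quad s(1)=50,
\]
with $s'(\tau_0),s'(\tau_3)>0$. Put $s_k(t)=h_ks(A_k(t-t_{k+1}))$ for $k>k_0$,
and $s_k=0$ otherwise. The driver of stage $k$ will translate the fluid inside it
by approximately $(-s_k,s_k)$ in the variable $y$.

Let $J=1000$. The \textbf{nominal position} $\bar y^j(t)$ of packet $j$ is defined
by
\[
\bar y_1^j(t)=\sum_{k\le j+J}\big(50h_k-s_k(t)\big),\qquad
\bar y_1^j(t)+\bar y_2^j(t)=100\sum_{k\le j}h_k-19901\,h_j ,
\]
where the sums extend to $k=-\infty$. We write
$\bar X_i^j=e^{-\bar y_i^j}$ and $\bar d^j=\bar y_2^j-\bar y_1^j$. The packet is
at rest until the beginning of stage $j+J$, and is called \textbf{released} from
then on. Put
\[
\rho_k=\bar y_2^{k-J}(0)-34h_k,\qquad \rho_k'=\rho_k+17h_k .
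\]
Summing the geometric series gives the following facts.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The ratio $\rho_k/h_k=(50+\eta)/(q-1)$ does not depend on $k$. In
particular $\rho_{k+1}-\rho_k=(50+\eta)h_k$.
\item Before its release, packet $j$ has nominal depth $\rho_{j+J}+34h_{j+J}$,
and $\bar d^j\le-10^5h_j$.
\item In stage $k$ the released packets, $j\ge k-J$, have a common value of
$\bar y_1^j$, which exceeds $\rho_{k+2}+10^5h_k$. Moreover
$\bar y_2^j\ge\rho_k+34h_k$ and $\bar y_2^{j+1}-\bar y_2^j=(100+\eta)h_j$.
\item In stage $j+l$, $0\le l\le J$, we have
$\bar d^j=\big(99-100l-2(10^4-s)+\eta\big)h_j$.
\end{enumerate}

\subsection{Drivers}

Let $Z$ be smooth and nondecreasing, with $Z=0$ on $(-\infty,0]$ and $Z=1$ on
$[1,\infty)$. Choose a smooth $\beta\ge0$ that equals $\max|s'|$ on
$[\tau_0,\tau_3]$ and is supported in a slightly larger closed interval. We take
this interval so close to $[\tau_0,\tau_3]$ that $s'>0$ on the two added pieces
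and $s>200$ on the left one. Then $\alpha=s'+\beta$ is nonnegative. Put
\[
\Sigma(\tau,\zeta)=\alpha(\tau)Z(\zeta)-\beta(\tau)Z(\zeta-2).
\]
We have $\Sigma\ge s'$ for $\zeta\ge1$, with equality for $\zeta\ge3$. Also
$\Sigma\ge0$ if $\zeta\le2$ or $\tau\notin(\tau_1,\tau_2)$. Finally,
\begin{equation}
\label{eq:glaeser}
|\partial_\tau\partial_\zeta\Sigma|\le C\sqrt{\Sigma_+}\,.
\end{equation}
For $\zeta\le2$ this follows from the inequality $|u'|^2\le2\|u''\|_\infty u$ for
nonnegative $u$, applied to $\alpha$ and $Z$. For $\zeta\ge2$ it holds because
$\Sigma\ge c$ wherever $\beta'\ne0$.

Put $\sigma_k=\sum_{k_0\le i<k}h_i$, so that $h_k/2\le\sigma_k\le Ch_k$ for
$k>k_0$. The \textbf{model strain} of driver $k$ is
\[
\Sm_k(t,\rho)=\sigma_k+h_kA_k\,\Sigma\Big(A_k(t-t_{k+1}),\frac{\rho-\rho_k}{h_k}\Big).
\]
Its \textbf{model flow} is given by $\dot y=\Sm_k(t,\rho(y))(-1,1)$, $t\in\R$.
This flow preserves $\mu$. It is bi-Lipschitz with constant $C$, because
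$\partial_\rho\Sm_k$ is $O(A_k)$ in stage $k$ and zero at other times. Let $t_k'$
be the first time in stage $k$ at which $s=100$.

\begin{lemma}
\label{lem:model}
Let $k>k_0$, $h=h_k$ and $A=A_k$. There is a function $\Omega_k(t,y)$, constant
along the model flow, with the following properties.
\begin{enumerate}
\item $\Omega_k=\frac\pi2\partial_\rho\Sm_k$ on the diagonal, $|\Omega_k|\le CA$,
and $\Omega_k(t)$ is Lipschitz with constant $L=CA^{3/2}/h$.
\item For $0\le t\le t_k$, we have $\rho\ge\rho_k-o(h)$ and $\mu\le\rho_k+3h$ on
$\supp\Omega_k(t)$. On this support $d\le-ch/A$ if $t\le t_{k+1}$, and
$d\ge ch/A$ if $t=t_k$.
\item For $t\le t_k'$, the points of $\supp\Omega_k(t)$ with $\mu>\rho_k+h$ have
$d\le-2h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along every trajectory $d\to\pm\infty$ as $t\to\pm\infty$, so every trajectory
meets the diagonal. We give it the value of
$\frac\pi2\partial_\rho\Sm_k=\frac\pi2A\,\partial_\zeta\Sigma$ at a meeting point.
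To see that the choice of the point does not matter, put $\zeta=(\mu-\rho_k)/h$.
If $\zeta\le2$, then $\Sm_k>0$ along the trajectory and there is only one meeting.
If $\zeta\ge3$, the value is always zero. Let $2<\zeta<3$, and suppose that there
is a meeting at some $\tau<\tau_0$. It is the only one up to $\tau_1$. After it,
$\dot\rho\le-\dot s_k$ as long as $\rho\ge\rho_k+h$. Hence $\rho\le\rho_k+h$ at
$\tau_1$. At such depths $\Sm_k$ is always positive, so the particle never
returns. The same argument backward in time applies to a meeting at
$\tau>\tau_3$. So if there are several meetings, they all occur in
$[\tau_0,\tau_3]$, where $\beta$ is constant. Thus $\Omega_k$ is well defined.

Suppose that a trajectory meets the diagonal at a point where $\Sigma\ge0$. A
small change $\delta y$ of the trajectory changes the meeting time by at most
$C|\delta y|/\Sm_k$. By \eqref{eq:glaeser},
\[
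|\partial_t\partial_\rho\Sm_k|\le CA^2\sqrt\Sigma\le CA^{3/2}(1+A\Sigma)
\le CA^{3/2}\,\Sm_k/h ,
\]
and $|\partial_\rho^2\Sm_k|\le CA/h$. So the Lipschitz constant of $\Omega_k$ at
this trajectory is at most $CA^{3/2}/h$. Any other trajectory has $\zeta>2$, and
has $d<0$ at $\tau_0$ and $d>0$ at $\tau_3$. Near it, $\Omega_k$ is a function of
$\mu$ alone with derivative $O(A/h)$. This proves (a).

A trajectory with a nonzero value has $0\le\zeta\le3$ and meets the diagonal only
when $c\le\tau\le1-c$. We have $\Sm_k=\sigma_k$ outside these times, and also
where $\rho\le\rho_k$. Since $\sigma_kt_k=o(h)$, this gives (b). If moreover
$\zeta>1$, then $\zeta\ge2$, and the trajectory does not meet the diagonal before
$s$ reaches $200$. Until then $\dot d\ge2\dot s_k$ whenever $-2h\le d\le0$. So if
$d>-2h$ at a time $t\le t_k'$, there would be a meeting before $s$ exceeds $101$.
This proves (c).
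\end{proof}

\subsection{The Datum and Its Truncations}

Fix $\chi\in C_c^\infty((1,2)^2)$ with $\chi\ge0$ and $\chi\not\equiv0$. Define
$K_j$ and $\eps_j>0$ by
\[
K_j=e^{10^4h_j},\qquad \eps_j^2K_j=e^{207h_j}.
\]
The datum has three kinds of \textbf{components}.
\begin{itemize}
\item The \textbf{driver} $B_k$, $k>k_0$, is $\Omega_k(0)$ mollified in $y$ at
scale $1$.
\item The \textbf{timer} $W_k$, $k\ge k_0$, is
$\frac\pi2Z'\big((\mu-\rho_k')/h_k\big)\,Z\big(2-|d|/h_k\big)$.
\item The \textbf{packet} $f_j$, $j>k_0$, is
$\eps_jK_j^{-1}\partial_{a_2}\big(\chi(a)\sin K_ja_2\big)$, where
$a_i=x_i/\bar X_i^j(0)$.
\end{itemize}
In order of increasing depth we find $B_k$, $W_k$, $f_{k-J}$, $B_{k+1}$, centered
at depths about $17h_k$, $17h_k$ and $16h_k$ apart. Let $\omega_0$ be the sum of
all components. For $n>k_0$ and $\lambda\in[-1,1]$, let $\omega_0^{n,\lambda}$ be
the sum of the drivers and timers with $k\le n+J$, the packets with $j<n$, and the
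\textbf{seed}
\[
\lambda\,\eps_n^2\,\partial_{a_1}^2\chi(a),\qquad a_i=x_i/\bar X_i^n(0),
\]
which takes the place of $f_n$ and is counted as a packet.

\begin{lemma}
\label{lem:norms}
For every $p\in[1,\infty)$, the $L^p$ norms of $\omega_0$ and
$\omega_0^{n,\lambda}$ are at most $C\Theta(p)$, and
$\omega_0^{n,\lambda}\to\omega_0$ in $L^p$ as $n\to\infty$, uniformly in
$\lambda$.
\end{lemma}

\begin{proof}
The supports of the components are disjoint. Those of $B_k$, $W_k$ and $f_{k-J}$
have total area at most $e^{-\rho_k}$, and these components are bounded by
$CA_k$. We have $A_k\le\Theta(p)$ if $h_k\le p$. Since $A_{k+1}\le2A_k$, it
follows that $A_k\le C\Theta(p)(1+h_k/p)^C\le C\Theta(p)e^{\rho_k/2p}$ for all
$k$. So the three components contribute at most $(C\Theta(p))^pe^{-\rho_k/2}$ to
the $p$-th power of the norm. Both assertions follow by summation.
\end{proof}

\section{The Background Flow}
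\label{sec:background}

In this section and the next, $\omega$ is the smooth solution with datum
$\omega_0^{n,\lambda}$, on $[0,t_{k_0+1}]$. The symbols $B_k$, $W_k$, $f_j$ now
denote the components transported by its flow. We regard $[0,t_{n+J+1}]$ as stage
$n+J+1$; it has no driver or timer of its own. By Lemma~\ref{lem:norms} the
velocity is uniformly bounded, so $|x|=o(1)$ on $\supp\omega$.

In stage $k$, the \textbf{dust} consists of the packets with $h_j>10h_k$ and of
the drivers and timers with $h_i>100h_k$. Wherever it is located,
\begin{equation}
\label{eq:dust}
\text{the dust contributes at most $K_k^{-4}$ to $S_i(x)$ if $\rho(x)\ge0$ and
$y_i\le25\rho_k$.}
\end{equation}
For the packets this follows from Lemma~\ref{lem:KS}(c), because their amplitudes
are at most $K_k^{-4.8}$. A driver or timer of index $m$ induces a velocity at
most $CA_me^{-\rho_m+5h_m}$, by conservation of area. Over the dust these bounds
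add up to less than $e^{-50\rho_k}$. We will evaluate $S_i$ only at points with
$y_i\le25\rho_k$; by (G1), these include the nominal positions of the packets
that are not dust. The components that are not dust are bounded by $CA_k$.

The \textbf{debris} in stage $k$ consists of the drivers and timers of index
larger than $k$ that are not dust. It also includes $W_k$ from the first time at
which $s=2$.

\begin{proposition}
\label{prop:background}
In stage $k$, the components that are not dust are located as follows.
\begin{enumerate}
\item $|\rho-\rho_i|\le5h_i$ on $B_i$, and $|\rho-\rho_i'|\le5h_i$ on $W_i$,
unless the component is debris.
\item On the debris, $d\ge\sqrt{h_k}$ and $\rho_k-5h_k\le\rho\le\rho_{k+2}$. Until
$s$ reaches $2$, also $\rho\ge\rho_k+40h_k$.
\item On $f_j$ we have $|y-\bar y^j(t)|=o(h_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by continuity in time. We assume (a), (b), and (c) with the bound
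$h_j/100$, up to a given time, and recover them with room to spare. We leave the
dust out of all strains. By \eqref{eq:dust}, its effect on the rates is smaller
than the error terms below. The other components satisfy $|\omega|\le C\rho$, as
Lemma~\ref{lem:sep}(b) requires, and the packets contribute $O(1)$ to the strain.

\emph{Step 1: drivers and timers before their stage.} Let $\St_i^{\rm out}(t)$ be
the strain at depth $\rho_i-6h_i$, and let $\delta_i$ be the supremum of
$|\St_i^{\rm out}-\sigma_i|$ over the times $t\le t_i$ under consideration. We
prove by induction that
\begin{equation}
\label{eq:delta}
\delta_{i+1}\le(1+Ct_{k_0})\,\delta_i+C .
\end{equation}
Since $\delta_{k_0}=0$, this gives $\delta_i\le Ci(1+Ct_{k_0})^i\le\sqrt{h_i}$,
which we may use at step $i$. Let $t\le t_{i+1}$, $h=h_i$ and $A=A_i$. By
Lemma~\ref{lem:sep}(b), the other components contribute
$\St_i^{\rm out}+O(e^{-h})$ to both rates where $|\rho-\rho_i|\le6h$.

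Let $\tilde B$ be $B_i(0)$ translated by $(-1,1)\int_0^t\St_i^{\rm out}$, and let
$E=\|B_i-\tilde B\|_\infty$. By Lemma~\ref{lem:model}(b) and
$\delta_i\le\sqrt h$, the function $\tilde B$ is supported in $\{d\le-ch/A\}$. We
apply Lemma~\ref{lem:small}(b) to $\tilde B$ and Lemma~\ref{lem:KS}(c) to
$B_i-\tilde B$. Near $\supp\tilde B$, the rates then differ from
$\St_i^{\rm out}$ by at most $C(hE+e^{-ch/A})$. Differentiating $B_i-\tilde B$
along the particle trajectories, we get
\[
E(t)\le CL\int_0^t\big(hE+e^{-ch/A}\big)\dd t' .
\]
As $Lh\le CA^{3/2}=o(h/A)$, Gr\"onwall's inequality gives $E\le e^{-ch/A}$ with a
smaller $c$. So the particles of $B_i$ follow the translation up to $o(1)$, and
the strain of $B_i$ is $O(1)$.

For the timer, let $\tilde W$ be $W_i(0)$ transported by the model flow of the
strain $\sigma_i+hZ((\rho-\rho_i')/h)$. This flow is bi-Lipschitz and moves points
by $o(h)$. So $\tilde W$ is $C/h$-Lipschitz and equals
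$\frac\pi2Z'((\rho-\rho_i')/h)$ on the diagonal. Now let
$E=\|W_i-\tilde W\|_\infty$. By Lemma~\ref{lem:KS} and \eqref{eq:diag}, the rates
near $\supp\tilde W$ differ from the model strain by at most $C(1+\delta_i+hE)$.
The same Gr\"onwall argument gives $hE\le Ct_{k_0}(1+\delta_i)$. So the particles
of $W_i$ move by $o(h)$, and the total strain of $W_i$ is $h+O(1+hE)$. This proves
\eqref{eq:delta}.

\emph{Step 2: the debris in stage $k$.} Write $h=h_k$, $A=A_k$, $\ell=\sqrt h$,
and put
\[
\OO=\{d\ge\ell,\ \rho\le\rho_k+\tfrac32h\},\qquad
E(t)=\sup_{Q\setminus\OO}|B_k(t)-\Omega_k(t)| .
\]
By Step 1, $E(t_{k+1})\le CL\ell$, and at that time each particle of $B_k$ is
within $C\ell$ of a model trajectory in $\supp\Omega_k$. We add two assumptions to
the continuity argument: $E\le h^{-1/4}$, and each particle of $B_k$ stays within
$h^{3/4}$ of its model trajectory until it enters $\OO$.

The vorticity in $\{d\ge\ell\}$ contributes $O(1)$ to the strain. So by Step 1
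and \eqref{eq:diag}, the strain at depths $\rho\ge\rho_k-6h$ is
\begin{equation}
\label{eq:strain}
\St=\Sm_k+\St[W_k]+O(\ell+hE).
\end{equation}
Here $0\le\St[W_k]\le Ch$, and $\St[W_k]=O(1)$ for $\rho\le\rho_k+6h$. By
Lemma~\ref{lem:KS},
\[
\dot\rho=-\St+O(A)\quad\text{on }\{d>0\},\qquad
\dot d=2\St+O(A\ell)\quad\text{on }\{d=\ell\}.
\]
Consider depths between $\rho_k-6h$ and $\rho_{k+2}$. Wherever $\Sigma\ge0$ we
have $\St\ge h/3$. There, particles cross $\{d=\ell\}$ only in the direction of
increasing $d$, and $\dot\rho\le-h/4$ on $\{d\ge\ell\}$. In particular a particle
cannot leave $\OO$ at these depths. Since $\St\le Ch$ for $\rho\le\rho_k$, and the
stage has length $o(1)$, the debris and the particles of $B_k$ in $\OO$ keep
$\rho\ge\rho_k-o(h)$.

Until $s$ reaches $2$, the timer $W_k$ is $h$-separated from the other components,
and its own contribution to the rates is $O(h)$. So it moves by
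$(-s_k,s_k)+o(h)$, and lies in $\{d\ge h\}$ when it becomes debris. The other
debris starts in $\{d>\ell\}$, with $|\rho-\rho_{k+1}|\le5h_{k+1}$, by the end of
Step 3 for the preceding stage. Up to time $t_k'$ we have $\Sigma\ge0$ everywhere,
and on the debris $\dot\rho=-\dot s_k+O(h)$ as long as $\rho\ge\rho_k+h$. By (G1),
all debris lies in $\OO$ from time $t_k'$ on. This proves (b).

\emph{Step 3: the driver in stage $k$.} Let $x\notin\OO$ be within $2h^{3/4}$ of
$\supp\Omega_k(t)$. We claim that
\begin{equation}
\label{eq:rates}
|S_i(x)-\Sm_k(t,\rho(x))|\le C(A\ell+hE)\qquad(i=1,2),
\end{equation}
unless $x$ lies in the layer $\{d\ge\ell,\ 0<\rho-\rho_k-\frac32h\le1\}$. For
$|d|\le\ell$ this is Lemma~\ref{lem:KS} with \eqref{eq:strain}. For $d<-\ell$, the
box $\mathcal R(x)$ lies in $\{d<0\}$. For $d>\ell$, Lemma~\ref{lem:model}(c)
shows that $t>t_k'$. In both cases $\mathcal R(x)$ meets neither $\OO$ nor the
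debris. So the supremum in Lemma~\ref{lem:KS}(b) is at most $2E+CL$, and
\eqref{eq:rates} follows because $|d|\le Ch$. In the layer the left side of
\eqref{eq:rates} is at most $CAh$, and a particle in the layer enters $\OO$ within
a time $4/h$.

Follow the particle at a point outside $\OO$ backward, until time $t_{k+1}$ or
until $|\rho-\rho_k|=6h$, where $B_k=\Omega_k=0$. This piece of trajectory avoids
$\OO$. Differentiating $B_k-\Omega_k$ along it gives
\[
E(t)\le CL(\ell+A)+CL\int_{t_{k+1}}^t(A\ell+hE)\dd t' .
\]
The stage has length $1/A$, and $Lh/A\le C\sqrt A$. So \eqref{eq:Asmall} gives
\[
E\le CL\ell\,e^{C\sqrt A}\le h^{-1/2+o(1)}.
\]
By \eqref{eq:rates} and Gr\"onwall's inequality, the particles of $B_k$ stay
within $h^{1/2+o(1)}$ of their model trajectories until they enter $\OO$. This
improves the two added assumptions and proves (a). At time $t_k$, by
Lemma~\ref{lem:model}(b), all of $B_k$ and all the debris lie in
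$\{d\ge\ell,\ |\rho-\rho_k|\le5h\}$, as the next stage requires.

\emph{Step 4: the packets.} By Lemma~\ref{lem:KS}(c), the packets together
contribute $O(h_j)$ to the rates on $f_j$. By (G2) and (G3), the drivers and
timers are $\min\{h_j,h_k\}^{1/2}$-separated from $f_j$. Their strain at the depth
of $f_j$ is $O(h_j)$ before the release, by Step 1, and $\dot s_k+O(h_j)$ after
it, by \eqref{eq:strain}. By Lemma~\ref{lem:sep}(b), the velocity $\dot y$ on
$f_j$ differs from the nominal one by $O(h_j)$. Since $t\le t_{k_0}=o(1)$, this
proves (c).
\end{proof}

\section{The Packets}
\label{sec:packets}

We fix a packet $f_j$, which we follow as long as it is not dust, and write
$h=h_j$, $K=K_j$, $\eps=\eps_j$. We write $u\la u'$ if $u\le e^{\eta h}u'$, and
$u\approx u'$ if $u\la u'\la u$. Thus constants and powers of $h$ are $\approx1$,
and $\eps_k\approx\eps$ for $|k-j|\le J$. Note that $K^{-1/2}\le\eps\le K^{-0.48}$.

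Let $I_k$ be the interval of times in stage $k$ at which $s\ge9000$, and let
$t_k^*$ be its left endpoint. We call $f_j$ \textbf{young} up to time $t_j^*$ and
\textbf{old} afterward. It receives a perturbation during $I_{j+1}$ and passes it
on during $I_j$.

\subsection{Moving Frames}

Let $f_j$ be young, and let $\Phi$ correspond to the sum of all components other
than $f_j$ and the dust. By Proposition~\ref{prop:background} and (G2)--(G4),
these components are $\sqrt h$-separated from $f_j$ and from the horizontal
segments that join it to the $x_2$-axis. We remove the flow of the stream function
$-x_1x_2\Phi(t,0,x_2)$, which maps horizontal lines to horizontal lines and so
does not bend the crests. Starting from $x_i=\bar X_i^j(0)a_i$, this flow has the
form
\[
x_1=X_1(t)\,\frac{a_1}{g'(a_2)},\qquad x_2=X_2(t)\,g(a_2),
\]
where $X_1X_2$ is constant, and $g$ depends on $t$ and solves
\[
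\partial_tg=-g\,\big(\Phi(t,0,X_2g)-\Phi(t,0,X_2)\big).
\]
By Lemma~\ref{lem:sep}(b), $\|g-\mathrm{id}\|_{C^3([1/2,3])}=o(1)$. Moreover
$X_i\approx\bar X_i^j$, and $d(t):=\log(X_1/X_2)$ is Lipschitz with constant
$Ch^2$. These statements hold as long as the packet stays in the box
$a\in[\frac12,3]^2$, and Lemma~\ref{lem:frames} shows that it does. Norms in the
variable $a$ are taken on this box.

In the variable $a$ the packet is transported by a divergence-free field
$V=\Vs+\Ve$. Here $\Vs$ is induced by the packet itself, and $\Ve$ comes from
$\Phi(t,x)-\Phi(t,0,x_2)$ and from the dust. A velocity $v$ contributes
\begin{equation}
\label{eq:V}
V_2=\frac{v_2}{X_2g'},\qquad V_1=\frac{g'v_1}{X_1}+\frac{a_1g''}{g'}V_2 .
\end{equation}
We have
\begin{equation}
\label{eq:F}
f_j=\divop_aF,\qquad F(t)=F(0)-\int_0^tVf_j\dd t',
\end{equation}
with $F(0)=(0,\eps K^{-1}\chi\sin Ka_2)$, or $F(0)=(\lambda\eps^2\partial_1\chi,0)$
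for the seed.

For an old packet we use the variable $\hat x=(x_1/X_1,x_2/X_2)$. We continue
$X_1$ and $X_2$ by $\dot X_1=\St_*X_1$ and $\dot X_2=-\St_*X_2$, where $\St_*$ is
the total strain of the young packets and of the drivers and timers that are not
dust. At time $t_j^*$ the change of variables $\hat x=(a_1/g',g)$ preserves area.

\begin{lemma}
\label{lem:frames}
\begin{enumerate}
\item While $f_j$ is young, $|V|\la\eps$ and $|F|\la\eps^2$.
\item While $f_j$ is young, $K|\Ve|\la e^{7h+4d}+K^{-2}$. If the contribution of
$f_{j+1}$ is omitted, the bound is $e^{-193h+4d}+K^{-2}$.
\item During $I_j$, the velocity of $f_j$ in the variable $\hat x$ is
$\la\eps K^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sep}(a), a component contributes to $\Ve$ through a kernel which,
together with its derivatives $z_i\partial_{z_i}$, is $O(\varpi X_1^2/R^2)$. Also
$\int\varpi|\omega|\dd y\le Ch^2$ over the components in $\Phi$. If
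$e^d\le K^{-2}$, this and \eqref{eq:dust} give $|\Ve|\la K^{-4}$. Otherwise we are
in a stage $k\le j+300$. By (G3), the drivers, timers and unreleased packets then
have $R\ge K^9X_1$, and their contribution is negligible. There are at most $C$
released packets $f_i$ that are not dust. Their amplitudes are $\la\eps$, and (G3)
gives
\begin{equation}
\label{eq:coupling}
\varpi X_1^2/R^2\la e^{4d-200h}\quad\text{for }i=j+1,\qquad
\varpi X_1^2/R^2\la e^{4d-400h}\quad\text{for }i\ne j,j+1 .
\end{equation}
Hence $|\Ve|\la\eps$. Lemma~\ref{lem:KS}(c) gives $|\Vs|\la\eps$, and (a) follows.

Next consider any old packet in a stage $k$ in which it is not dust. Its rates
differ from $\St_*$ by $\la\eps_k$. Indeed, the old packets contribute
$\la\eps_k$ by Lemma~\ref{lem:KS}(c). The other components that are not dust lie at
smaller depth, and they contribute to the difference through kernels of size
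$O(\varpi|x|^2/R^2)$. This gives $\la\eps_k$ for the released young packets, and
at most $K_k^{-4}$ for the rest, by (G3). So an old packet stays in a fixed compact
subset of $Q$ in its variable $\hat x$, and we can continue \eqref{eq:F} in that
variable. We conclude that in stage $k$ every released packet that is not dust is,
in its own frame, the divergence of a compactly supported field of size
$\la\eps_k^2$.

An integration by parts now replaces the amplitude $\eps$ by $\eps^2$ in the
estimates above for the separated packets. Since $K\eps^2=e^{207h}$,
\eqref{eq:coupling} gives (b). For (c), the young packets contribute $\la\eps^2$
for the same reason. By Lemma~\ref{lem:small}(a), the old packets induce a velocity
$\la\eps^2\max\{X_1,X_2\}$. During $I_j$ we have $e^{|d|}\le K^{1/5}$ by (G4). So
the velocity in the variable $\hat x$ is $\la\eps^2K^{1/5}\le\eps K^{-1/4}$.
\end{proof}

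\subsection{Self-Interaction of a Packet}

We call a time \textbf{thin} if $f_j$ is young and $e^d\le K^{-3/4}$. Put
\[
\kappa(t,a_1,a_1',a_2)=\tfrac12\big(e^{-\nu|a_1-a_1'|}-e^{-\nu(a_1+a_1')}\big),
\qquad \nu=\frac{Ke^d}{g'(a_2)^2}.
\]
This kernel is positive. Uniformly in $\nu$, the quantities $\kappa$,
$|\partial_{a_2}\kappa|$ and $\int|\partial_{a_1}\kappa|\dd a_1'$ are bounded.

\begin{lemma}
\label{lem:wave}
Let $w(a)$ be complex valued and supported in $[1,2]^2$, with $\|w\|_{C^1}\le C$.
At a thin time, the velocity of the vorticity $\Re(we^{iKa_2})$ satisfies, on the
box,
\[
\frac{g'v_1}{X_1}=\Re\Big(ie^{iKa_2}\int\kappa\,w(a_1',a_2)\dd a_1'\Big)+O(K^{-1/4}).
\]
\end{lemma}

\begin{proof}
Fix $x$, with coordinates $a$, and use \eqref{eq:kernel}. The second term
contributes $O(e^{2d})$. On the strip $\{z_1\le CX_1\}$ the modulus of the first
term has integral $O(1)$, and the part with $|z_2-x_2|\ge K^{1/8}X_1$ has integral
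$O(K^{-1/4})$. On the remaining part $|z_2-x_2|\le K^{-5/8}X_2$. There, by
Taylor's formula, the vorticity differs by $O(K^{-1/4})$ from the real part of
\[
w\Big(\frac{z_1g'(a_2)}{X_1},a_2\Big)\,e^{iKa_2+i\xi(z_2-x_2)},\qquad
\xi=\frac K{X_2g'(a_2)} .
\]
So we may use this function on the whole half-plane $\{z_1>0\}$. Its stream
function is given by the Green function
$-(2\xi)^{-1}(e^{-\xi|x_1-z_1|}-e^{-\xi(x_1+z_1)})$ of $\partial_1^2-\xi^2$ on the
half-line, and $v_1=-\partial_2\psi$ gives the formula.
\end{proof}

For $j<n$, let $U$ be the contribution of $f_{j+1}$ to $\Ve_2$ during $I_{j+1}$,
and let $U=0$ at other times. The bending that $f_j$ receives is the phase
\[
\vartheta(a)=K\int_{I_{j+1}}U(t,a)\dd t .
\]
Let $\mathcal F$ be the set of thin times after $I_{j+1}$. For a function $u(a)$
we write $[u]=u(a_1,a_2)-u(a_1',a_2)$, and we introduce the positive measure
\[
\mathrm{d}\mathfrak n=\tfrac14\mathbf 1_{\mathcal F}(t)\,\kappa\,
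\chi(a_1,a_2)\chi(a_1',a_2)\dd a_1\dd a_1'\dd a_2\dd t .
\]

\begin{lemma}
\label{lem:response}
Let $j<n$, and assume that $K\int\|U\|_{C^1}\dd t\le\frac12$. Then, for every
$\varphi\in C^2$,
\[
\eps^{-2}\int f_j(t_j^*)\,\varphi\dd a
=-\int\sin[\vartheta]\;[\partial_1\varphi]\dd\mathfrak n
+O\big(e^{-140h}\|\varphi\|_{C^2}\big).
\]
\end{lemma}

\begin{proof}
We first show that $U$ is the only significant source of bending:
\begin{equation}
\label{eq:onlyU}
K\int_0^{t_j^*}\|V_2-U\|_\infty\dd t\le e^{-150h}.
\end{equation}
Put $\TT(t)=K\int_0^t\|V_2\|_\infty\dd t'$. By continuity and the assumption on
$U$, it suffices to prove \eqref{eq:onlyU} on an interval on which $\TT\le1$. There
\eqref{eq:F} gives $|F_2|\le C\eps/K$. We push $F$ forward to the variable $x$ and
apply Lemma~\ref{lem:small}(a) with $r=X_2/K$. The velocity induced by the packet
then satisfies
\begin{equation}
\label{eq:selfv}
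|v|\la X_1\|F_1\|_\infty+\eps X_2/K .
\end{equation}
With \eqref{eq:V} and Lemma~\ref{lem:frames} this gives
\begin{equation}
\label{eq:thick}
|V_2|+|\Ve|\la\eps^2\ \text{ at all times},\qquad
|V_1|\la\eps K^{-1/4}\ \text{ at times that are not thin}.
\end{equation}

The particles have moved by $\la\eps$ in $a_1$ and by at most $\TT/K$ in $a_2$.
Hence $|f_j-\eps\chi\cos Ka_2|\la\eps(\TT+\eps)$. At a thin time we apply
Lemma~\ref{lem:wave} to the main term and Lemma~\ref{lem:KS}(c) to the difference,
and find
\[
|f_jV_1-\eps^2u\sin2Ka_2|\la\eps^2(\TT+K^{-1/4}),\qquad
u=-\tfrac12\chi\int\kappa\,\chi(a_1',a_2)\dd a_1' .
\]
Here $\|u\|_{C^1}\le C$. Let $\bar u$ be the integral of $u$ over the thin times up
to $t$. Adding $\nabla^\perp(\eps^2\bar u\cos(2Ka_2)/2K)$ to $F$ does not change
its divergence. It removes the oscillating term from $F_1$ and otherwise changes
$F$ by $O(\eps^2/K)$. So \eqref{eq:selfv}, applied to the new field, gives
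\begin{equation}
\label{eq:loop}
K\|\Vs_2(t)\|_\infty\la\eps+e^{207h+d}\big(K^{-1/4}+\TT(t_-)\big),
\end{equation}
where $t_-$ is the last thin time not later than $t$.

We combine \eqref{eq:loop} with Lemma~\ref{lem:frames}(b), (G2) and (G4). Up to
the end of stage $j+4$ we have $e^d\la e^{-301h}$. So
$\TT\la e^{-94h}\TT+e^{-1197h}$, and hence $\TT\la e^{-1197h}$. At later times
outside $I_{j+3}\cup I_{j+2}\cup I_{j+1}$ we have $e^d\la e^{-1901h}$, and these
times add $\la e^{-1694h}$ to $\TT$. For $l=3,2,1$ the interval $I_{j+l}$ contains
no thin time, and $e^d\la e^{(99-100l)h}$ on it. So it adds
\[
\la e^{(306-100l)h}\big(K^{-1/4}+\TT(t_{j+l}^*)\big)+e^{(403-400l)h}
\]
to $\TT$. This gives $\TT(t_{j+2}^*)\la e^{-797h}$ and then
$\TT(t_{j+1}^*)\la e^{-397h}$. For $l=1$ and $V_2-U$ in place of $V_2$, the last
term is replaced by $e^{-197h}$. So the left side of \eqref{eq:onlyU} is
$\la e^{-191h}$, as required.

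Now we use
\[
\int f_j(t_j^*)\varphi\dd a=\int f_j(0)\varphi\dd a
+\int_0^{t_j^*}\!\!\int f_j\,(V_1\partial_1\varphi+V_2\partial_2\varphi)\dd a\dd t,
\]
with $\|\varphi\|_{C^2}\le1$. By \eqref{eq:thick}, the initial term, the term with
$V_2$, and the times that are not thin contribute $\la\eps^2K^{-1/4}$. At a time
in $\mathcal F$, \eqref{eq:onlyU} and the bound on $U$ give
\[
f_j=\eps\chi\cos(Ka_2-\vartheta)+O(\eps e^{-150h}).
\]
Lemma~\ref{lem:wave} with $w=\chi e^{-i\vartheta}$ then shows that, up to an error
$\la\eps^2e^{-150h}$,
\[
f_jV_1=-\frac{\eps^2}2\,\chi(a)\int\kappa\,\chi(a_1',a_2)
\Big(\sin[\vartheta]+\sin\big(2Ka_2-\vartheta(a)-\vartheta(a_1',a_2)\big)\Big)\dd a_1' .
\]
The second sine contributes $O(\eps^2/K)$, by an integration by parts in $a_2$. The
first gives the main term, after symmetrization in $a_1$ and $a_1'$. At the thin
times before $I_{j+1}$ the same computation applies with $\vartheta=0$.
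\end{proof}

\subsection{Transfer to the Next Packet}

For a function $\varphi(\hat x)$ put
\[
\langle\varphi\rangle_j=\eps_j^{-2}\int f_j(t_j^*)\,\varphi\dd\hat x,\qquad
m_j=\langle\hat x_1^3\hat x_2\rangle_j .
\]
Norms of $\varphi$ are taken on $[\frac14,4]^2$. We call $f_j$ \textbf{good} if
\[
|\langle\varphi\rangle_j|\le e^{-1.9h_j}\|\varphi\|_{C^2}\ \text{ for all }\varphi,
\qquad
|\langle\varphi\rangle_j|\le e^{-100h_j}\|\varphi\|_{C^2}\ \text{ if $\varphi$ is
linear in }\hat x_1 .
\]

\begin{proposition}
\label{prop:transfer}
Let $k_0<j<n$, and let $f_{j+1}$ be good. Then
\[
m_j=\Gamma m_{j+1}+O(e^{-2.6h}),\qquad\text{where }\Gamma>0\text{ and }\Gamma\approx e^h .
\]
If in addition $|m_j|\le e^{-1.95h}$, then $f_j$ is good.
\end{proposition}

\begin{proof}
We first compute $\vartheta$. Let $\tilde X_1,\tilde X_2$ be the scales of
$f_{j+1}$, and let $\tilde R$ be the larger one. During $I_{j+1}$, (G3) and (G4)
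give
\[
\tilde X_1\approx X_1,\qquad \tilde X_2\approx e^{-100h}X_2,\qquad
\max_{I_{j+1}}e^d\approx e^{-h},\qquad \tilde R\la e^{-h}X_2 .
\]
By \eqref{eq:multipole}, the stream function of $f_{j+1}$ near $f_j$ is
$\frac1\pi\sum_{l\ge1}l^{-1}M_l\Im x^{-2l}$, with
$M_l=\int f_{j+1}\Im z^{2l}\dd z$. By Lemma~\ref{lem:frames}(c), the integrals
that define $\langle\varphi\rangle_{j+1}$ change by
$\la K^{-1/4}\|\varphi\|_{C^1}$ during $I_{j+1}$. The polynomial $\Im z^{2l}$ is
divisible by $z_1z_2$. So, uniformly in $l$,
\[
|M_l|\la C^l\eps^2e^{-1.9h}(\tilde X_1\tilde X_2)^2\tilde R^{2l-2},
\]
and for $l=1$ we may replace $e^{-1.9h}$ by $e^{-100h}$.

The field $U$ comes from this stream function minus its part linear in $x_1$. We
have $\Im x^{-2l}=(-1)^lx_2^{-2l}\Im(1-ix_1/x_2)^{-2l}$, so what remains of this
factor is $O(C^lX_1^3X_2^{-2l-3})$ in $C^2$ of the variable $a$. Since
$V_2=\partial_{a_1}\psi/(X_1X_2)$, the $l$-th term contributes
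\[
\la C^le^{7h+4d}\,e^{-1.9h}\,(\tilde R/X_2)^{2l-2}
\]
to $K\|U\|_{C^1}$, with the same improvement for $l=1$. This is $\la e^{-97h}$
for $l=1$, $\la e^{-0.9h}$ for $l=2$, and $\la e^{-2.9h}$ for the sum over
$l\ge3$. In particular Lemma~\ref{lem:response} applies.

For $l=2$ we use
$\Im x^{-4}=4x_1x_2^{-5}-20x_1^3x_2^{-7}+O(x_1^5x_2^{-9})$. The last term
contributes $\la e^{-2.9h}$ to $\vartheta$. During $I_{j+1}$ the function $g$
changes by $\la\eps$ in $C^1$, since only the released packets contribute more than
$K^{-4}$ to the derivatives $x_2\partial_2D\Phi$. Hence
\[
\vartheta=-\gamma\,a_1^2\,b(a_2)+O(e^{-2.8h}),\qquad
\gamma=\frac{30K}\pi\int_{I_{j+1}}M_2X_1^2X_2^{-8}\dd t,
\]
where $b=g^{-7}(g')^{-3}$ at time $t_{j+1}^*$, and $|\gamma|\la e^{-0.9h}$. In
$\Im z^4=4z_1^3z_2-4z_1z_2^3$ the second term is linear in $z_1$. Therefore
$\gamma=\Gamma_1m_{j+1}+O(e^{-90h})$, where
\[
\Gamma_1=\frac{120}\pi K\eps_{j+1}^2\int_{I_{j+1}}
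\tilde X_1^4\tilde X_2^2X_1^2X_2^{-8}\dd t
\approx\int_{I_{j+1}}e^{7h+6d}\dd t\approx e^h .
\]
The last step uses that $d$ is $Ch^2$-Lipschitz.

We now apply Lemma~\ref{lem:response}. In the variable $a$, the function
$\hat x_1^3\hat x_2$ is $a_1^3\,b_*(a_2)$, with $b_*=g/(g')^3$ at time $t_j^*$.
Since $|\vartheta|^3\la e^{-2.7h}$, we obtain
\[
m_j=\Gamma_2\gamma+O(e^{-2.6h}),\qquad
\Gamma_2=3\int[a_1^2]^2\,b\,b_*\dd\mathfrak n .
\]
The integrand is nonnegative, and $\Gamma_2\le C$. By (G4), $e^d$ decreases to
about $K^{-2}$ between $I_{j+1}$ and $t_j^*$. So $\mathcal F$ contains an interval
of length $ch^{-2}$ on which $\frac12\le\nu\le2$. On it $\kappa\ge c$. Hence
$\Gamma_2\approx1$, and the first assertion holds with
$\Gamma=\Gamma_1\Gamma_2$.

If $|m_j|\le e^{-1.95h}$, then $|\gamma|+|\vartheta|\la e^{-1.95h}$, and
Lemma~\ref{lem:response} gives the first condition for a good packet. A function
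that is linear in $\hat x_1$ is linear in $a_1$, so it has
$[\partial_1\varphi]=0$. This gives the second condition.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

The moment $m_j$ refers to a frame that depends on the solution. We replace it by
a fixed linear functional. With $\bar X_i=\bar X_i^j(t_j^*)$, put
\[
\mathcal M_j[\omega]=\eps_j^{-2}\bar X_1^{-4}\bar X_2^{-2}
\int_{\{|y-\bar y^j(t_j^*)|\le h_j/100\}}\omega(t_j^*,x)\,x_1^3x_2\dd x .
\]
Let $\omega^{n,\lambda}$ be the smooth solution with datum $\omega_0^{n,\lambda}$,
and let $k_0<j\le n$. By Proposition~\ref{prop:background}, the region of
integration contains $f_j$ and otherwise only dust. By the amplitude and area
bounds used for \eqref{eq:dust}, the dust contributes $O(K_j^{-1})$. Hence
\begin{equation}
\label{eq:observable}
\mathcal M_j[\omega^{n,\lambda}]=\Gamma_0\,m_j+O(K_j^{-1}),\qquad
\Gamma_0>0,\quad\Gamma_0\approx1 .
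\end{equation}
We now fix $q$, and then $k_0$, so that all the preceding estimates hold with
$|\eta|\le10^{-3}$.

\begin{lemma}
\label{lem:shoot}
Let $k_0<j\le n$. There is a compact interval $\Lambda_j\subset[-1,1]$ that is
mapped onto $[-e^{-2h_j},e^{-2h_j}]$ by
$\lambda\mapsto\mathcal M_j[\omega^{n,\lambda}]$, and $f_j$ is good for every
$\lambda\in\Lambda_j$.
\end{lemma}

\begin{proof}
The map is continuous, because smooth solutions depend continuously on their data.
If it takes values above $e^{-2h_j}$ and below $-e^{-2h_j}$ on an interval, then
some compact subinterval is mapped onto $[-e^{-2h_j},e^{-2h_j}]$. On this
subinterval $|m_j|\le e^{-1.95h_j}$, by \eqref{eq:observable}.

We argue by downward induction on $j$. For the seed, Lemma~\ref{lem:frames}(a)
gives
\[
\langle\varphi\rangle_n=\lambda\int\chi\,\partial_{a_1}^2\big(\varphi(a_1/g',g)\big)\dd a
+O(K_n^{-1/4}\|\varphi\|_{C^1}).
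\]
So $m_n$ equals $\lambda$ times a factor in $[c,C]$, up to $O(K_n^{-1/4})$. This
gives $\Lambda_n$. On it $|\lambda|\le Ce^{-1.95h_n}$, and the same formula shows
that the seed is good.

Given $\Lambda_{j+1}$, Proposition~\ref{prop:transfer} and \eqref{eq:observable}
show that on this interval
\[
\mathcal M_j=\Gamma'\mathcal M_{j+1}+O(e^{-2.5h_j}),\qquad \Gamma'\ge e^{0.9h_j}.
\]
Where $\mathcal M_{j+1}=\pm e^{-2h_{j+1}}$, we therefore have
$\pm\mathcal M_j>e^{-2h_j}$. This gives $\Lambda_j\subset\Lambda_{j+1}$, and $f_j$
is good on it by Proposition~\ref{prop:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the domain be $\R^2$. Given $T>0$, choose $j>k_0$ with $t_j^*<T$, and let
$|\mathfrak m|\le e^{-2h_j}$. For each $n\ge j$, Lemma~\ref{lem:shoot} gives
$\lambda_n$ such that the global smooth solution $\omega^n=\omega^{n,\lambda_n}$
satisfies $\mathcal M_j[\omega^n]=\mathfrak m$.

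By Lemma~\ref{lem:norms}, the $\omega^n$ are bounded in $L^\infty_tL^p_x$ for every
$p<\infty$, and their data converge to $\omega_0$. So the velocities are uniformly
bounded and uniformly H\"older continuous in space, the supports lie in
$\{|x|\le C(1+t)\}$, and $\partial_t\omega^n$ is bounded in $W^{-1,p}$ for
$1<p<\infty$. By the Arzel\`a-Ascoli theorem, a subsequence converges weakly in
each of these $L^p$, locally uniformly in time, to some $\omega$. The velocities
converge locally uniformly. They also converge in $L^2$, because the vorticities
have mean zero, so that the velocities are $O(|x|^{-2})$ at infinity. Hence
$\omega$ is a weak solution with datum $\omega_0$ and constant energy, and
$\mathcal M_j[\omega]=\mathfrak m$.

The velocity of $\omega$ lies in $L^\infty_tW^{1,p}_x$ for $2\le p<\infty$. By the
theory of DiPerna and Lions \cite{DL}, a weak solution in $L^\infty_t(L^1\cap L^2)_x$
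of the transport equation with such a divergence-free velocity is renormalized,
preserves its distribution function, and is continuous in time in each $L^p$,
$p<\infty$, that contains its datum. A complete proof in the present setting is in
Section~3 of \cite{Co1}. Different values of $\mathfrak m$ give solutions that
differ at time $t_j^*<T$. This proves (ii) and (iii), and Lemma~\ref{lem:norms}
gives (i) with a constant $C$. We remove the constant by the symmetry
$\omega(t,x)\mapsto C^{-1}\omega(C^{-1}t,x)$.

On the torus or the disk we use the same datum. Up to time $t_{k_0}$ the vorticity
stays in a small neighborhood of the origin. There the stream function differs from
the planar one by a harmonic function that is odd in each variable, and whose
derivatives are bounded in terms of $\|\omega_0\|_{L^1}$. This function has the
form $-x_1x_2\Phi_0$, with $\Phi_0$ smooth and even in each variable. So it obeys
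the bounds that Lemma~\ref{lem:sep} gives for a bounded source at depth $1$. We
count it as one more source outside all the components, together with the timers.
The only change is that $\delta_{k_0}=O(1)$ in \eqref{eq:delta}, and the rest of
the proof is the same.
\end{proof}

\end{document}
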